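\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[Existence of a Smith Normal Form]{The Existence of a Smith Normal Form of a Multivariate Matrix is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A matrix over a multivariate polynomial ring may or may not have a Smith
normal form. Bessenrodt and Stanley found a combinatorial family that
does, and Stanley drew attention to the problem of deciding which
matrices do. We show that no algorithm decides this over
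$\zz[x_1,\dots,x_8]$, or over $K[x_1,\dots,x_8]$ for any field $K$ of
characteristic~0. This remains true for $18\times18$ matrices that have a
fixed determinant and are locally equivalent to a fixed Smith form. We
also show that no algorithm decides whether a projective module over a
finitely generated commutative ring is free. The proof embeds a group of
differential forms in $K_1$ of a family of singular plane curves.
\end{abstract}

\maketitle

C. Bessenrodt and R. P. Stanley \cite{b-s} showed that certain matrices
of generating functions for skew diagrams have a Smith normal form (SNF)
over a polynomial ring in many variables, where no general principle
guarantees one. Kuperberg \cite{kup} had conjectured Smith forms for
matrices that count plane partitions, and further combinatorial examples
appear in \cite{arg,c-s,m-st}. Existence has had to be proved afresh for
each family. In his survey, Stanley \cite[\S2.1]{survey} remarked that he
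knew of no work on deciding whether a given matrix over
$\qq[x_1,\dots,x_n]$ or $\zz[x_1,\dots,x_n]$ has an SNF. Here we prove
that (a) no algorithm decides this when $n\geq8$, and (b) no algorithm
decides whether an algebraic vector bundle on a certain fixed affine
hypersurface is trivial. The coefficients may lie in $\zz$ or in any
field of characteristic~0.

All rings are commutative with identity. Two square matrices $M,M'$ over
a ring are \emph{equivalent} if $M'=PMQ$, where $P$ and $Q$ are
invertible over that ring. A \emph{diagonal form} of $M$ is a diagonal
matrix equivalent to $M$. It is an \emph{SNF} if each diagonal entry is a
multiple of the next, which is the ordering used in \cite{b-s}. If $M$
has an SNF, then for each $k$ its $k\times k$ minors generate a principal
ideal. This test goes back to Frost and Storey \cite{f-s}. It is not
sufficient in general, but it has been proved sufficient for several
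special classes of matrices; see \cite{cgl,lrwx} and their references,
and see \cite{biv} for recent work on two variables. Our matrices will
all pass it.

Given a ring $R$, an element $F\in R$, and an $m\times m$ matrix $G$
over $R$, define two matrices over $R[s]$ by
$$ M(F,G)=\left[\begin{array}{cc} sI_m & G\\ 0&(s-F)I_m\end{array}\right],
\qquad
S_m(F)=\left[\begin{array}{cc} s(s-F)I_m & 0\\ 0&I_m\end{array}\right]. $$
For instance, let $R=\zz$, $F=5$, and $m=1$. The entries of each of
$$ \left[\begin{array}{cc} s&4\\0&s-5\end{array}\right],\qquad
   \left[\begin{array}{cc} s&2\\0&s-5\end{array}\right] $$
generate the unit ideal of $\zz[s]$. By Theorem~\ref{thm:lift} below, the
first has an SNF and the second does not, because $4\equiv-1$ and
$2\not\equiv\pm1\pmod5$. Our main result says that over a larger ring
$R$ such matrices cannot be told apart effectively.

\begin{theorem}\label{thm:main}
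Let $R=\zz[x_1,\dots,x_7]$. There are a polynomial $F\in R$, a
$9\times9$ matrix $G(X)$ over $R[X]$, and a recursively enumerable but
nonrecursive set $H$ of nonnegative integers, such that the matrices
$$ M_n=M(F,G(x_1^n)),\qquad n\geq0, $$
have the following properties.
\begin{enumerate}
\item[(a)] If $n\in H$, then $M_n$ has the SNF $S_9(F)$ over $R[s]$.
\item[(b)] If $n\notin H$ and $K$ is a field of characteristic $0$, then
$M_n$ has no diagonal form over $K[x_1,\dots,x_7,s]$.
\item[(c)] Every $M_n$ is equivalent to $S_9(F)$ over $R_\fp[s]$, for
every prime ideal $\fp$ of $R$. Hence $M_n$ and $S_9(F)$ have the same
ideals of minors.
\end{enumerate}
In particular, no algorithm decides whether a matrix with entries in
$\zz[x_1,\dots,x_8]$ has an SNF, or a diagonal form, over that ring or
over $K[x_1,\dots,x_8]$.
\end{theorem}

The last assertion persists with more variables, since the extra ones
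can be set equal to~0.

We will pass from Smith forms to invertible matrices modulo $F$
(Theorem~\ref{thm:lift}), from these to differential forms
(Theorem~\ref{thm:curve}), and from differential forms to the halting
problem (Theorem~\ref{thm:forms}). The first step is an explicit case of
Milnor's patching of projective modules \cite[\S2]{milnor}.

\begin{theorem}\label{thm:lift}
Let $R$ be an integral domain, let $F\in R$ be a nonzero nonunit, and let
$G$ be an $m\times m$ matrix over $R$ that is invertible modulo $F$. Put
$M=M(F,G)$ and $D=R[s]/(s(s-F))$. The following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is equivalent to $S_m(F)$ over $R[s]$;
\item[(ii)] $M$ has a diagonal form over $R[s]$;
\item[(iii)] $\coker M\cong D^m$;
\item[(iv)] $G$ is congruent modulo $F$ to an element of $\GL_m(R)$.
\end{enumerate}
The implication \textup{(iv)}$\Rightarrow$\textup{(i)} holds for any ring
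$R$ and any $F\in R$.
\end{theorem}

\textbf{Proof.} Assume (iv), say $G=G_0+FY$ with $G_0\in\GL_m(R)$. A
block column operation and a block row operation replace $G$ by
$G-sY+(s-F)Y=G_0$. Pivoting on $G_0$ then gives (i), which implies (ii).

We have $M=sI-J_G$, where
$J_G=\left[\begin{smallmatrix}0&-G\\0&FI\end{smallmatrix}\right]$. Thus
$\coker M$ is $R^{2m}$ with $s$ acting as $J_G$. Since $J_G(J_G-F)=0$,
this is a $D$-module. Suppose that $M$ has a diagonal form with entries
$d_1,\dots,d_{2m}$. Each $d_i$ divides $s(s-F)$, so up to a unit it is
$1$, $s$, $s-F$, or $s(s-F)$. Modulo the proper ideal $(s,F)$ the
cokernel of $M$ is free of rank $m$, so exactly $m$ of the $d_i$ are
nonunits. Since $\det M$ has degree $2m$ in $s$, each of these is
$s(s-F)$ up to a unit. This proves (iii).

Finally assume (iii). We already know that $\coker M(F,I)\cong D^m$, so
$TJ_I=J_GT$ for some $T\in\GL_{2m}(R)$. Both $J_I$ and $J_G$ have kernel
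$R^m\oplus0$. Hence
$T=\left[\begin{smallmatrix}T_1&T_2\\0&T_3\end{smallmatrix}\right]$ with
$T_1,T_3\in\GL_m(R)$. The upper right blocks give $GT_3=T_1-FT_2$, and
(iv) follows. $\ \ \Box$

\medskip

To study condition (iv) we need some notation from \cite{milnor}. For a
ring $A$, let $E_m(A)$ be the group generated by the $m\times m$
elementary matrices $e_{ij}(a)$. Let $\GL(A)$ and $E(A)$ be the unions of
the $\GL_m(A)$ and of the $E_m(A)$. Then $K_1(A)=\GL(A)/E(A)$, and
$SK_1(A)$ is the subgroup of classes of determinant~1. The group $K_2(A)$
is the kernel of the map from the Steinberg group $\St(A)$ onto $E(A)$.
We write these abelian groups additively. The module $\Omega_A$ of
K\"ahler differentials over $\zz$ is the abelian group generated by
symbols $b\,d\beta$, for $b,\beta\in A$, subject to additivity in each
argument and the rule $b\,d(\beta\beta')=b\beta\,d\beta'+b\beta'\,d\beta$.

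The heart of the proof is the choice of $F$. Fix $r\geq1$, let
$C=\zz[a_1,\dots,a_r]$ be a polynomial ring, and set $a_0=1$. Put
$$ \mu=2r+3,\qquad \delta_k=r+1+k\quad(0\leq k\leq r), $$
and define two elements of $C[\tau]$ by
$$ u=\tau^\mu,\qquad
   v=\tau^{\mu+1}\Bigl(1+\sum_{k=0}^r a_k\tau^{\delta_k}\Bigr). $$
For any $C$-algebra $B$, let $A_B=B[u,v]\subseteq B[\tau]$. We use the
same letters for elements of $C[\tau]$ and their images in $B[\tau]$.

The ring $C[\tau]$ is free over $C[u]$, with basis
$1,\tau,\dots,\tau^{\mu-1}$. Let $F(u,V)\in C[u][V]$ be the
characteristic polynomial of multiplication by $v$. Let $\Delta\in C[u]$
be the determinant of the matrix expressing $1,v,\dots,v^{\mu-1}$ in this
basis. Since $v^j\in u^j(\tau^j+\tau^{j+1}C[\tau])$, we have
$$ \Delta=u^{\mu(\mu-1)/2}\Delta_1,\qquad \Delta_1\in1+uC[u]. $$
So $\Delta$ is a nonzerodivisor in $B[u]$ for every $B$. It follows that
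\begin{equation}\label{eq:hyp}
A_B\cong B[U,V]/(F(U,V)),\qquad \Delta B[\tau]\subseteq A_B,
\end{equation}
and that the monomials $u^iv^j$ with $i\geq0$ and $0\leq j<\mu$ form a
$B$-basis of $A_B$. Their orders in $\tau$ are distinct and make up the
semigroup $\Gamma$ generated by $\mu$ and $\mu+1$. Write $f_w$ for the
basis monomial of order $w\in\Gamma$, so that
$f_w=\tau^w+O(\tau^{w+\delta_0})$. The largest integer not in $\Gamma$ is
$\ph=\mu^2-\mu-1$, and
\begin{equation}\label{eq:gap}
\ph-\delta=(\delta-1)\mu+(\mu-1-\delta)(\mu+1)\in\Gamma
\quad\text{for }1\leq\delta\leq\mu-1.
\end{equation}
Finally, define the group of \emph{relatively exact forms} by
$$ \Theta_B=dB+B\,da_1+\cdots+B\,da_r\subseteq\Omega_B. $$

\begin{theorem}\label{thm:curve}
There are homomorphisms $\xi_B\colon\Omega_B\to SK_1(A_B)$, natural in
the $C$-algebra $B$, such that $\xi_B(\Theta_B)=0$. If $B$ is a
polynomial ring in finitely many variables over a field of
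characteristic $0$, with any $C$-algebra structure, then
$\ker\xi_B=\Theta_B$.
\end{theorem}

An example shows where the relations come from. Let $r=1$ and $a=a_1$.
Then $u=\tau^5$, $v=\tau^6+\tau^8+a\tau^9$, and $\ph=19$. Suppose that
$\qq\subseteq B$. We will see that $SK_1(A_B)$ receives the 1-forms on
$B[\tau]$ modulo exact forms, forms coming from $A_B$, and forms of high
order in $\tau$. Up to terms of order at least 20,
$$ uv^2=\tau^{17}+2\tau^{19},\qquad
   u^2v=\tau^{16}+\tau^{18}+a\tau^{19},\qquad v^3=\tau^{18}. $$
For $\beta\in B$, integrate the forms $\beta v^2\,du$ and $\beta uv\,du$
by parts with respect to~$\tau$. This shows that the two forms
$$ \tau^{19}\Bigl(\frac{d\beta}{19}-\frac{d\beta}{17}\Bigr),\qquad
   \tau^{19}\Bigl(\frac{d(a\beta)}{19}-\frac{a\,d\beta}{16}\Bigr) $$
vanish in the quotient. Hence so do $\tau^{19}d\beta$ and
$\tau^{19}\beta\,da$. The theorem says that no other form
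$\tau^{19}\omega$ vanishes, apart from sums of these.

The link between $SK_1$ of singular curves and differentials is due to
Krusemeyer \cite{kru}; see also \cite{grw}. The first of the two
relations reflects the behavior of forms on curves that are not
quasi-homogeneous, studied by Zariski \cite{zar} and Reiffen \cite{rei}.
The point of our curve is that it imposes any prescribed list of
relations $da_k=0$ while remaining a hypersurface.

We will use three published results.
\begin{enumerate}
\item[(K1)] If $B$ is a polynomial ring in finitely many variables over a
field, then $SK_1(B)=0$ \cite{bhs}, and $K_2(B)\to K_2(B[\tau])$ is an
isomorphism \cite{quillen}.
\item[(K2)] If $A$ is noetherian of Krull dimension $d$, then every
element of $K_1(A)$ is represented in $\GL_{d+1}(A)$, and
$\GL_m(A)\cap E(A)=E_m(A)$ for $m\geq d+2$ \cite{bass,vas}.
\item[(K3)] Let $\Lambda=B\oplus I$, where $B$ is a subring containing
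$\qq$ and $I$ is a nilpotent ideal. Then there is an isomorphism, natural
in $(\Lambda,I)$,
$$ \ker\bigl(K_2(\Lambda)\to K_2(B)\bigr)\cong
   \ker\bigl(\Omega_\Lambda/d\Lambda\to\Omega_B/dB\bigr). $$
See Maazen and Stienstra \cite{m-s}, extending Bloch \cite{bloch}. This
is also a case of Goodwillie's theorem \cite{good}.
\end{enumerate}
We also need a familiar commutator identity. If $h\in\GL_p(A)$ and
$i\neq j$ are at most $p$, then
$$ h\,e_{ij}(ab)\,h^{-1}
  =\bigl[\,h\,e_{i,p+1}(a)\,h^{-1},\ h\,e_{p+1,j}(b)\,h^{-1}\bigr]. $$
The two matrices in the commutator are $\prod_l e_{l,p+1}(ah_{li})$ and
$\prod_l e_{p+1,l}(b(h^{-1})_{jl})$. Therefore:
\begin{enumerate}
\item[(E)] If a subring $A'\subseteq A$ contains the entries of $ah$ and
of $bh^{-1}$, then $h\,e_{ij}(ab)\,h^{-1}\in E(A')$.
\end{enumerate}

\medskip

\textbf{Proof of Theorem~\ref{thm:curve}.} First suppose that
$\qq\subseteq B$. Put $L=\mu^2(\mu-1)$ and $\Lambda=B[\tau]/(\tau^L)$,
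and let $\Lambda_0$ be the image of $A_B$ in $\Lambda$. Let
$W\subseteq\Omega_\Lambda$ be the sum of $d\Lambda$ and the image of
$\Omega_{\Lambda_0}$. It is a $\qq$-subspace. We claim that for
$\omega\in\Omega_B$,
\begin{equation}\label{eq:key}
\tau^\ph\omega\in W\iff\omega\in\Theta_B.
\end{equation}

If $w>\ph-\delta_0$ and $w\neq\ph$, then $\tau^w\in\Lambda_0$. Indeed,
$w\in\Gamma$ by \eqref{eq:gap} and the definition of $\ph$, and the order
of $f_w-\tau^w$ exceeds both $w$ and $\ph$, so we can use downward
induction on $w$. Thus $\tau^w\Omega_B\subseteq W$ for all such $w$.

Now fix $0\leq k\leq r$ and put $w=\ph-\delta_k$. By \eqref{eq:gap} we
have $f_w=u^iv^j$ with $i=\delta_k-1\geq1$ and
$j=\mu-1-\delta_k\geq1$. Since $2\delta_0>\delta_r$,
$$ f_w=\tau^w+j\sum_{l=0}^r a_l\tau^{\ph+l-k}+O(\tau^{\ph+1}). $$
Obtain $h\in B[\tau]$ from $f_w$ by dividing the coefficient of each
$\tau^p$ by $p$. For $\beta\in B$ we have
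$$ d(\beta h)=\mu^{-1}\beta u^{i-1}v^j\,du+d'(\beta h), $$
where $d'$ applies $d$ to the coefficients of the powers of $\tau$.
Hence $d'(\beta h)\in W$, and so
$$ d'(\beta h)-w^{-1}f_w\,d\beta\in W. $$
In this form the coefficient of $\tau^w$ cancels. Every other exponent
of $\tau$ that occurs is at least $\ph-r>\ph-\delta_0$. By the previous
paragraph we may discard all terms except the one in $\tau^\ph$. Dividing
by $j$ gives
$$ \tau^\ph\Bigl(\frac{d(a_k\beta)}{\ph}
   -\frac{a_k\,d\beta}{\ph-\delta_k}\Bigr)\in W. $$
For $k=0$ this says that $\tau^\ph d\beta\in W$ for all $\beta$. For
$k\geq1$ it then gives $\tau^\ph a_k\,d\beta\in W$, and therefore
$\tau^\ph\beta\,da_k\in W$. This proves one direction of \eqref{eq:key}.

For the converse, note that the $f_w$ with $w\in\Gamma$, $w<\ph$, and the
$\tau^w$ with $w\notin\Gamma$, $0\leq w\leq\ph$, together form a
$C$-basis of $C[\tau]/(\tau^{\ph+1})$. Let $\ell\colon C[\tau]\to C$ give
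the coordinate of $\tau^\ph$ in this basis. Extend $\ell$ to a $B$-linear
map $B[\tau]\to B$. Then $\ell(A_B)=0$ and $\ell(\tau^\ph)=1$. Define
$$ \Phi\colon\Omega_\Lambda\to\Omega_B/\Theta_B,\qquad
 \Phi\Bigl(\sum_w\tau^w\eta_w+f\,d\tau\Bigr)=\sum_w\ell(\tau^w)\,\eta_w, $$
where $\eta_w\in\Omega_B$ and $f\in B[\tau]$. This is well defined
because $L>\ph$. Since $\ell(\tau^w)$ is a polynomial in $a_1,\dots,a_r$,
the form
$$ \ell(\tau^w)\,d\beta=d\bigl(\ell(\tau^w)\beta\bigr)
   -\beta\,d\bigl(\ell(\tau^w)\bigr) $$
lies in $\Theta_B$. So $\Phi(d(\beta\tau^w))=0$, and $\Phi$ kills
$d\Lambda$. The image of $\Omega_{\Lambda_0}$ is spanned by the forms
$$ f\,d(\beta f_w)=ff_w\,d\beta+\beta f\,df_w
   \qquad(f\in A_B,\ \beta\in B,\ w\in\Gamma). $$
The map $\Phi$ kills the first term because $\ell(ff_w)=0$. It kills the
second because $f_w$ comes from $C[\tau]$, so that $df_w$ involves only
$d\tau$ and the $da_k$. Hence $\Phi(W)=0$. As
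$\Phi(\tau^\ph\omega)=\omega+\Theta_B$, this completes the proof of
\eqref{eq:key}.

Next we pass from $K_2$ to $K_1$. By \eqref{eq:hyp}, the ideal
$\fa=\Delta^2B[\tau]$ is contained in $A_B$. Given
$\kappa\in K_2(B[\tau]/\fa)$, lift it to $\tilde\kappa\in\St(B[\tau])$.
The matrix of $\tilde\kappa$ has determinant 1 and is congruent to $I$
modulo $\fa$, so it has entries in $A_B$ and defines a class
$\partial\kappa\in SK_1(A_B)$. Two lifts differ by a product of
conjugates of Steinberg generators with parameters in $\fa$. The matrix
of such a conjugate is $h\,e_{ij}(\Delta\cdot\Delta f)\,h^{-1}$ with
$h\in E(B[\tau])$ and $f\in B[\tau]$, and it lies in $E(A_B)$ by (E) and
\eqref{eq:hyp}. Thus $\partial$ is a well-defined homomorphism, natural
in $B$.

If $\kappa$ comes from $K_2(A_B/\fa)$, then we may take $\tilde\kappa$
from $\St(A_B)$, and so $\partial\kappa=0$. Conversely, suppose that
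$\partial\kappa=0$. Then some $\kappa'\in\St(A_B)$ has the same matrix as
$\tilde\kappa$. The reduction of $\kappa'$ lies in $K_2(A_B/\fa)$, and
$\tilde\kappa(\kappa')^{-1}\in K_2(B[\tau])$. Therefore
\begin{equation}\label{eq:mv}
\operatorname{im}K_2(A_B/\fa)\subseteq\ker\partial\subseteq
\operatorname{im}K_2(A_B/\fa)+\operatorname{im}K_2(B[\tau]).
\end{equation}

We have $\Delta^2=\tau^L\Delta_1^2$, and the two factors are comaximal
already in $C[u]$. Hence $B[\tau]/\fa=\Lambda\times\Lambda'$ with
$\Lambda'=B[\tau]/(\Delta_1^2)$, and the subring $A_B/\fa$ is
$\Lambda_0\times\Lambda_0'$ for some $\Lambda_0'\subseteq\Lambda'$. Both
$\Lambda$ and $\Lambda_0$ are the direct sum of $B$ and a nilpotent
ideal. So their groups $K_2$ and $\Omega/d$ split, compatibly, into the
corresponding group for $B$ and the kernel appearing in (K3), which we
call the relative part. For $\omega\in\Omega_B$, let
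$\kappa(\omega)\in K_2(\Lambda)$ correspond under (K3) to
$\tau^\ph\omega$. By \eqref{eq:key}, the element $\kappa(\omega)$ comes
from the relative part of $K_2(\Lambda_0)$ if and only if
$\omega\in\Theta_B$. Define
$$ \sigma_B(\omega)=\partial(\kappa(\omega),0)\in SK_1(A_B). $$
This homomorphism is natural in $B$, and it kills $\Theta_B$ by
\eqref{eq:mv}. Now suppose that $B$ is a polynomial ring over a field and
that $\sigma_B(\omega)=0$. Apply \eqref{eq:mv} and project to the
relative part of $K_2(\Lambda)$. By (K1) the group $K_2(B[\tau])$
projects to 0, so $\kappa(\omega)$ comes from the relative part of
$K_2(\Lambda_0)$. Thus $\omega\in\Theta_B$, and the theorem is proved for
algebras containing $\qq$.

It remains to clear denominators. For this we use the dilation argument
of Suslin \cite{suslin}, in the following form.
\begin{enumerate}
\item[(D)] Let the ring $A$ be torsion-free as an abelian group, and let
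$h(\lambda)\in E((\qq\otimes A)[\lambda])$ satisfy $h(0)=I$. Then
$h(N\lambda)\in E(A[\lambda])$ for all sufficiently divisible integers
$N>0$.
\end{enumerate}
To see this, write $h$ as a product of matrices
$e_{ij}(c)\,e_{ij}(\lambda f(\lambda))$ with $c\in\qq\otimes A$, and move
the constant factors to the right. Their product is $h(0)=I$. Hence $h$
is a product of matrices $h_1e_{ij}(\lambda f(\lambda))h_1^{-1}$ with
$h_1\in E(\qq\otimes A)$. Choose an integer $N_1>0$ clearing the
denominators of $h_1$, and apply (E) with $a=N_1$ and
$b=(N/N_1)\lambda f(N\lambda)$. This proves (D).

Let $b,\beta$ be indeterminates. Represent
$\sigma_{\qq\otimes C[b,\beta]}(b\,d\beta)$ by a matrix $g(b,\beta)$ of
determinant 1 over $(\qq\otimes A_C)[b,\beta]$. By naturality,
substituting elements of any $C$-algebra $B\supseteq\qq$ for $b$ and
$\beta$ gives a representative of $\sigma_B(b\,d\beta)$. In particular
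$g(0,\beta)$ represents 0. Multiplying by its inverse, we may assume that
$g(0,\beta)=I$. With further indeterminates $b',\beta',\lambda$, consider
the matrices
\begin{gather*}
g(\lambda b+\lambda b',\beta)\,g(\lambda b,\beta)^{-1}
   g(\lambda b',\beta)^{-1},\\
g(\lambda b,\beta+\beta')\,g(\lambda b,\beta)^{-1}
   g(\lambda b,\beta')^{-1},\\
g(\lambda b,\beta\beta')\,g(\lambda b\beta,\beta')^{-1}
   g(\lambda b\beta',\beta)^{-1},\\
g(\lambda b,a_k)\qquad(1\leq k\leq r).
\end{gather*}
Each equals $I$ at $\lambda=0$. Each is trivial in $K_1$ of
$(\qq\otimes A_C)[b,b',\beta,\beta',\lambda]$, since $\sigma$ is a
homomorphism that kills $\Theta$. By (D) we can choose $N>0$ so that
$g(Nb,\beta)$ has entries in $A_C[b,\beta]$, and so that at $\lambda=N$
all the displayed matrices lie in $E(A_C[b,b',\beta,\beta'])$.

Now let $B$ be any $C$-algebra. Specializing the indeterminates shows
that the rule $b\,d\beta\mapsto[g(Nb,\beta)]$ respects the defining
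relations of $\Omega_B$. It therefore defines a natural homomorphism
$\xi'_B\colon\Omega_B\to SK_1(A_B)$, and this homomorphism kills each
$B\,da_k$. Lastly, the matrix $g(N,\beta)g(N,0)^{-1}$ equals $I$ at
$\beta=0$, and it lies in $E((\qq\otimes A_C)[\beta])$ because
$N\,d\beta$ is exact. By (D), with $\beta$ in place of $\lambda$, there
is an integer $N'>0$ such that $\xi'_B(d(N'\beta))=\xi'_B(d0)=0$ for all
$B$ and all $\beta\in B$. Put $\xi_B=N'\xi'_B$. Then $\xi_B$ kills
$\Theta_B$. If $\qq\subseteq B$, then
$\xi_B(\omega)=\sigma_B(NN'\omega)$, so $\xi_B$ and $\sigma_B$ have the
same kernel. $\ \ \Box$

\medskip

We now show that relative exactness is undecidable. Unsolvable problems
about linear partial differential equations have been known since the
work of Adler \cite{adler} and of Denef and Lipshitz \cite{d-l}; for
polynomial solutions see \cite{a-p}. Those arguments rest on Hilbert's
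tenth problem and its relatives. We need equations of a special shape,
and we obtain them from a counter machine. Recording configurations by
monomials in a module is a standard device; compare \cite{k-s,l-s}.

\begin{theorem}\label{thm:forms}
Let $B=\zz[x,y,t,z_1,z_2]$. There are polynomials $a_1,\dots,a_r\in B$,
an integer $l\geq1$, and a recursively enumerable but nonrecursive set
$H$, such that the forms $\omega_n=2x^nz_1^l\,dt$ satisfy the following.
If $n\in H$, then $\omega_n\in\Theta_B$. If $n\notin H$, then
$\omega_n\notin\Theta_{K\otimes B}$ for every field $K$ of
characteristic~$0$.
\end{theorem}

\textbf{Proof.} A \emph{two-counter machine} has finitely many states,
among them an initial state $q_0$ and a halting state $q_h$. A
\emph{configuration} $(q;i,j)$ consists of a state and two nonnegative
integers, the counters. Each state $q\neq q_h$ carries one instruction,
referring to one of the counters. The instruction is either ``add 1 and
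go to $q'$'' or ``if the counter is positive, subtract 1 and go to $q'$;
otherwise go to $q''$.'' By a theorem of Minsky \cite{minsky}, there is
such a machine for which the set
$$ H=\{n:\text{the machine reaches $q_h$ from }(q_0;n,0)\} $$
is not recursive. This set is clearly recursively enumerable.

Identify $(q;i,j)$ with the element $x^iy^j\ep_q$ of the free
$\zz[x,y]$-module with basis $\{\ep_q\}$. We make a finite list of
vectors $V_\nu=\sum_qV_{\nu q}\ep_q$, each paired with a set of variables
$Y_\nu\subseteq\{x,y\}$.
\begin{itemize}
\item An addition to the first counter contributes $\ep_q-x\ep_{q'}$,
with the set $\{x,y\}$.
\item A test of the first counter contributes $x\ep_q-\ep_{q'}$, with the
set $\{x,y\}$, and $\ep_q-\ep_{q''}$, with the set $\{y\}$.
\item Instructions for the second counter contribute in the same way,
with $x$ and $y$ interchanged.
\item The halting state contributes $\ep_{q_h}$, with the set $\{x,y\}$.
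\end{itemize}
The products of the $V_\nu$ with monomials in $Y_\nu$ are exactly the
configurations in state $q_h$ and the differences between a configuration
and its successor. Consider the equation
\begin{equation}\label{eq:lin}
\sum_\nu u_\nu V_\nu=x^n\ep_{q_0}.
\end{equation}
If $n\in H$, then summing along the computation gives a solution with
$u_\nu\in\zz[Y_\nu]$. If $n\notin H$, then there is no solution with
$u_\nu\in K[Y_\nu]$. For let $\chi$ be the $K$-linear functional that is
0 on the configurations from which the machine halts and 1 on all others.
Then $\chi$ kills the left-hand side of \eqref{eq:lin} but not the
right-hand side.

We convert \eqref{eq:lin} into a differential system, whose unknowns are
polynomials in $x,y,t$. It has one equation for each $\nu$ and one for
each state $q$:
\begin{gather}
d\gamma_\nu+t\,d\beta_\nu+\sum_{\zeta\in Y_\nu}\zeta\,d\gamma_{\nu\zeta}=0,
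   \label{eq:one}\\
\sum_\nu V_{\nu q}\,d\beta_\nu+t\,(d\alpha_q+x\,d\alpha'_q+y\,d\alpha''_q)
 =\begin{cases}2x^n\,dt,&q=q_0,\\0,&q\neq q_0.\end{cases}\label{eq:two}
\end{gather}
Suppose that $u_\nu\in\zz[Y_\nu]$ solve \eqref{eq:lin}. Then
\eqref{eq:one} is satisfied by
$$ \beta_\nu=2tu_\nu,\qquad
\gamma_{\nu\zeta}=t^2\frac{\partial u_\nu}{\partial\zeta},\qquad
\gamma_\nu=t^2u_\nu-t\beta_\nu-\sum_{\zeta\in Y_\nu}\zeta\gamma_{\nu\zeta}. $$
Define $\alpha'_q,\alpha''_q$ by
$2\sum_\nu V_{\nu q}\,du_\nu=\alpha'_q\,dx+\alpha''_q\,dy$, and put
$\alpha_q=-x\alpha'_q-y\alpha''_q$. Then \eqref{eq:two} holds as well. So
the system has a solution in $\zz[x,y,t]$ when $n\in H$.

Conversely, take a solution in $K[x,y,t]$, with differentials taken over
$K$. By \eqref{eq:one}, the polynomial
$g_\nu=\gamma_\nu+t\beta_\nu+\sum_\zeta\zeta\gamma_{\nu\zeta}$ satisfies
$dg_\nu=\beta_\nu\,dt+\sum_\zeta\gamma_{\nu\zeta}\,d\zeta$. Since $K$ has
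characteristic 0, both $g_\nu$ and $\beta_\nu=\partial g_\nu/\partial t$
lie in $K[Y_\nu,t]$. Take the coefficient of $dt$ in \eqref{eq:two} and
set $t=0$. We find that the polynomials
$u_\nu=\frac12(\partial\beta_\nu/\partial t)|_{t=0}\in K[Y_\nu]$ solve
\eqref{eq:lin}. Hence $n\in H$.

Finally we merge the equations into one. Rename the unknowns
$\theta_1,\dots,\theta_r$. Number the equations $0,1,\dots,l$, beginning
with \eqref{eq:two} for $q_0$, and write the left-hand side of equation
$i$ as $\sum_kp_{ik}\,d\theta_k$. The coefficients $p_{ik}\in\zz[x,y,t]$
do not depend on $n$. Put
$$ a_k=\sum_{i=0}^l p_{ik}\,z_1^{l-i}z_2^i. $$
The system now reads $\sum_ka_k\,d\theta_k=\omega_n$. If $n\in H$, it
has an integral solution, so
$$ \omega_n=d\Bigl(\sum_ka_k\theta_k\Bigr)-\sum_k\theta_k\,da_k\in\Theta_B. $$
Suppose instead that $\omega_n\in\Theta_{K\otimes B}$. Passing to
differentials over $K$, we can write
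$\omega_n=dh-\sum_k\theta_k\,da_k$ with $h,\theta_k\in K\otimes B$. Give
$z_1,z_2,dz_1,dz_2$ degree 1 and the other variables degree 0. Taking
parts of degree $l$, we may assume that $\theta_k\in K[x,y,t]$ and that
$h$ is homogeneous of degree $l$. Then
$$ \omega_n-\sum_ka_k\,d\theta_k=d\Bigl(h-\sum_ka_k\theta_k\Bigr). $$
The left-hand side involves neither $dz_1$ nor $dz_2$. So
$h-\sum_ka_k\theta_k$ is independent of $z_1,z_2$, and being homogeneous
of degree $l>0$ it vanishes. Thus the $\theta_k$ solve the system, and
$n\in H$. $\ \ \Box$

\medskip

The pieces can now be assembled into the \textbf{proof of
Theorem~\ref{thm:main}.} Take $B$, $a_1,\dots,a_r$, $l$, and $H$ from
Theorem~\ref{thm:forms}, so that $B$ is a $C$-algebra. Let $R=B[U,V]$, a
polynomial ring over $\zz$ in seven variables, with $x_1=x$. Let
$F=F(U,V)\in R$, so that $A_B=R/(F)$ by \eqref{eq:hyp}. Since $F$ is
monic of positive degree in $V$, it is a nonzero nonunit over any
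coefficient field. The rings $A_B$ and $A_{B[X]}=R[X]/(F)$ have Krull
dimensions 7 and 8. By (K2), the class
$$ \xi_{B[X]}(2Xz_1^l\,dt)\in SK_1(A_{B[X]}) $$
is represented by a $9\times9$ matrix. Let $G(X)$ be any lift of this
matrix to $R[X]$, and put $G_n=G(x^n)$. By naturality, the reduction of
$G_n$ modulo $F$ lies in $\SL_9(A_B)$ and represents $\xi_B(\omega_n)$.

If $n\in H$, then $\xi_B(\omega_n)=0$ by Theorems~\ref{thm:curve}
and~\ref{thm:forms}. By (K2), the reduction of $G_n$ lies in $E_9(A_B)$.
Elementary matrices lift to $R$, so Theorem~\ref{thm:lift} gives (a).

Let $n\notin H$, and let $K$ be a field of characteristic 0. We claim
that for no $j\geq0$ is $G_n\oplus I_j$ congruent modulo $F$ to an
invertible matrix over $K\otimes R$. The determinant of such a matrix
would be a constant congruent to 1, hence equal to 1. By (K1) the matrix
would lie in $E(K\otimes R)$, and therefore
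$\xi_{K\otimes B}(\omega_n)=0$. Theorem~\ref{thm:curve} would then give
$\omega_n\in\Theta_{K\otimes B}$, contrary to Theorem~\ref{thm:forms}.
This proves the claim. The case $j=0$ and Theorem~\ref{thm:lift} give
(b).

For (c), note that if $F\in\fp$ then $G_n$ is invertible over $R_\fp$,
while if $F\notin\fp$ then $G_n\equiv I$ modulo $FR_\fp$. In both cases
the last sentence of Theorem~\ref{thm:lift} applies. Equality of two
ideals of $R[s]$ can be checked after localizing at the primes of $R$.

The sequence $M_n$ is computable, being obtained from one matrix by
substitution. Any algorithm as in the last assertion of the theorem would
therefore decide membership in $H$. $\ \ \Box$

\medskip

\textsc{Note.} Characteristic 0 is used in both
Theorem~\ref{thm:curve} and Theorem~\ref{thm:forms}. We have not settled
the problem over fields of positive characteristic, and we do not know
how far the number eight can be lowered.

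\medskip

We end with three consequences. Over a polynomial ring with coefficients
in a field, the Quillen--Suslin theorem says that finitely generated
projective modules are free, and Suslin \cite{suslin} showed that
$\SL_m=E_m$ for $m\geq3$. Both results have been made algorithmic
\cite{lo-st,p-w}. Parts (a) and (b) below show that after imposing a
single equation, the corresponding questions cannot be decided.

\begin{theorem}\label{thm:cons}
Keep the notation of the proof of Theorem~\ref{thm:main}. Put
$A=R/(F)$ and $D=R[s]/(s(s-F))$, and let $K$ be a field of
characteristic~$0$.
\begin{enumerate}
\item[(a)] Each $\coker M_n$ is a projective $D$-module of rank $9$. It
is free if $n\in H$. If $n\notin H$, then it is not stably free, even
after tensoring with $K$. Thus no algorithm decides whether a finitely
presented projective module over the fixed ring $D$, or over
$K\otimes D$, is free or stably free.
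\item[(b)] The reduction of $G_n$ is a product of elementary matrices in
$\SL_9(A)$, or in $\SL_9(K\otimes A)$, if and only if $n\in H$.
\item[(c)] There is no recursive function $\psi$ such that for every
$n\in H$ we have $PM_nQ=S_9(F)$ for some matrices $P,Q$ over
$\mathbb{C}[x_1,\dots,x_7,s]$ with entries of degree at most $\psi(n)$.
\end{enumerate}
\end{theorem}

\textbf{Proof.} By Theorem~\ref{thm:main}(c), the finitely presented
$D$-module $\coker M_n$ is locally free of rank 9. By
Theorem~\ref{thm:main}(a), it is free when $n\in H$. Moreover,
$$ \coker M_n\oplus D^j\cong\coker M(F,G_n\oplus I_j). $$
If $n\notin H$, then this module is not free after tensoring with $K$, by
Theorem~\ref{thm:lift} and the claim made in the proof of
Theorem~\ref{thm:main}(b). This proves (a). We saw that the reduction of
$G_n$ is elementary when $n\in H$, and the same claim gives the converse
in (b).

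For (c), observe that $PM_nQ=S_9(F)$ forces $\det P\cdot\det Q=1$, so
that $P$ and $Q$ are invertible. With a bound $\psi(n)$ on the degrees,
this matrix equation becomes a finite system of polynomial equations with
integer coefficients. Its solvability over $\mathbb{C}$ can be decided by
elimination. By Theorem~\ref{thm:main}(b) and the assumed property of
$\psi$, it would be solvable exactly when $n\in H$, which is impossible.
$\ \ \Box$

\end{document}
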